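# The quantum variance of arithmetic hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum variance of Hecke–Maass forms with spectral parameter at most $T$ on the Picard manifold is $O(T^{1+\varepsilon})$. This is the conjectured exponent; the trivial bound is $O(T^3)$. The same bound holds on the compact quotients attached to maximal quaternion orders over $\mathbb Q(i)$. The proof combines an inversion of the $K$-Bessel transform, a theta series at complex height, and local smoothing for the wave equation.

## 1. Introduction

Let $\mathcal O=\mathbb Z[i]$, and let $\mathbb H=\{(x,y):x\in\mathbb C,\ y>0\}$ be hyperbolic 3-space, with volume $dv=y^{-3}dx\,dy$. Let $\mathcal R\subset M_2(\mathbb C)$ be either $M_2(\mathcal O)$ (the *Picard case*) or a maximal order in a division quaternion algebra over $\mathbb Q(i)$ (the *compact case*). Put
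$$\mathcal R_n=\{\gamma\in\mathcal R:\det\gamma=n\},\qquad \Gamma=\mathcal R_1/\{\pm1\},\qquad M=\Gamma\backslash\mathbb H .$$
As usual, $M$ may be an orbifold.

Let $u_j$ be an orthonormal basis of Hecke–Laplace eigenfunctions for the cusp forms on $M$, or for the orthogonal complement of the constants in the compact case. Write the eigenvalues as $1+t_j^2$, with $\operatorname{Re}t_j\ge0$. There are $\asymp T^3$ indices with $|t_j|\le T$. The quantum variance of a function $f$ on $M$ is
$$V(T;f)=\sum_{|t_j|\le T}|\mu_j(f)-\langle f\rangle|^2,\qquad \mu_j(f)=\int_Mf|u_j|^2dv,\qquad \langle f\rangle=\frac{\int_Mf\,dv}{\operatorname{vol}M}.$$
The prediction of Feingold and Peres [FP] is that $V(T;f)$ has order $T$ in every dimension.

**Previous results.** For the modular surface, Luo and Sarnak [LS] proved the bound $T^{1+\varepsilon}$. Zhao [Zh] and Nelson [N] obtained asymptotic formulas for arithmetic surfaces. Much less is known in dimension three.

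* For compact negatively curved manifolds, Zelditch [Ze] saves a logarithm over the trivial bound.
* Arithmetic quantum unique ergodicity [SS] gives no rate. Zero-density methods give small power savings for almost all forms in related problems [HT].
* Li and Qi [LQ] recently proved the mean Lindelöf hypothesis for symmetric squares on Bianchi manifolds of class number one. By Rankin–Selberg theory this controls $V(T;f)$ when $f$ is an incomplete Eisenstein series. It does not cover cuspidal $f$ or compact $M$.
* For the Picard manifold, Cherubini and Katsivelos [CK] call the bound $V(T;f)\ll T^{q+\varepsilon}$ for all $f\in C_c^\infty(M)$ *Hypothesis QV*. They record the conjecture $q=1$, and say that they know of no non-trivial estimate.

We prove this conjecture. Let $\|f\|_{C^A}$ be the supremum of the covariant derivatives of $f$ of order at most $A$.

**Theorem 1.** *For every $\varepsilon>0$, every $T\ge1$ and every smooth $f$ on $M$,*
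$$V(T;f)\ll_{M,\varepsilon}T^{1+\varepsilon}\|f\|_{C^{24}}^2 .$$

Consequently, for fixed $f$ and $0<\delta<1$, we have $|\mu_j(f)-\langle f\rangle|\le |t_j|^{-\delta}$ for all but $O(T^{1+2\delta+\varepsilon})$ of the forms with $|t_j|\le T$. Thus almost all forms equidistribute at the rate predicted by the Riemann hypothesis (see [Mar]). We do not prove a matching lower bound or an asymptotic formula.

**Corollary 2.** *In the Picard case, for $f\in C_c^\infty(M)$,*
$$\int_M\#\{\gamma\in\Gamma:d(z,\gamma z)\le R\}\,f(z)\,dv(z)=\frac\pi2\langle f\rangle e^{2R}+O_{f,\varepsilon}\big(e^{(6/5+\varepsilon)R}\big).$$

The classical exponent is $3/2$ [LP]. The improvements in [CK] were conditional on Hypothesis QV.

**Corollary 3.** *Let $\psi$ be a fixed Hecke–Maass cusp form for $\mathrm{PGL}_2(\mathcal O)$. Summing over the Hecke–Maass cusp forms $u_j$ for that group,*
$$\sum_{t_j\le T}L(\tfrac12,u_j\times u_j\times\psi)\ll_{\psi,\varepsilon}T^{3+\varepsilon}.$$

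This is the Lindelöf bound on average. Convexity gives $T^{5+\varepsilon}$.

**Method.** Our argument resembles the scheme by which Bruggeman and Motohashi [BM, §§7–11] obtain their sum formula for the Picard group. A spectral sum is realized as an inner product of automorphic functions built from Lebedev ($K$-Bessel) transforms. The inner product is computed a second time from Fourier coefficients. The Bessel transform linking the two sides is then inverted.

Their Poincaré series do not produce the weights $\mu_j(f)$. We use a theta series instead, as Nelson [N] does for surfaces, so that lattice sums take the place of Kloosterman sums. We evaluate this series at a *complex* height $\eta+i\tau$, in the spirit of [BR]. It is a sum of products of a unary and a ternary theta series. The main new observation is that the ternary factor evolves in $\tau$ essentially by the wave equation on a 2-torus. The local smoothing theorem of Guth, Wang and Zhang [GWZ] then bounds it sharply in $L^4$ (§§4–5). A Bessel inversion (§6) carries the estimate back to real heights.

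**Notation.** We put $e[x]=\exp(2\pi i\operatorname{Re}x)$; the lattice $\mathcal O$ is self-dual for the pairing $e[xx']$. For functions of $x$, the norm $\|\cdot\|_p$ refers to the Haar probability measure on $\mathbb C/4\mathcal O$. The value of $\varepsilon$ may change from line to line, and implied constants may depend on $\varepsilon$ and $M$. Fix a smooth $w_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and is supported in $[0,4]$.

## 2. Known results

### 2.1. Bessel functions

For $\operatorname{Re}v>0$,
$$K_{it}(v)=\frac12\int_{\mathbb R}e^{-v\cosh r+itr}dr=\int_0^\infty e^{-v\cosh r}\cos(tr)\,dr.\tag{1}$$
Let $\operatorname{Re}t\ge0$, $|\operatorname{Im}t|\le1$ and $0\le\alpha<\pi/2$. Shifting the contour to $\operatorname{Im}r=\alpha$ gives
$$|K_{it}(v)|\le e^{-\alpha\operatorname{Re}t}K_1(\operatorname{Re}v\cos\alpha-|\operatorname{Im}v|\sin\alpha),\tag{2}$$
provided the last argument is positive. For $v>0$ and $|\phi|<\pi/2$, shifting to $\operatorname{Im}r=\pm\phi$ gives
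$$\cosh(\phi t)K_{it}(v)=\int_0^\infty e^{-v\cos\phi\cosh r}\cos(v\sin\phi\sinh r)\cos(tr)\,dr.\tag{3}$$
We also use the Parseval formula for the Lebedev transform (the spherical case of [BM, Lemma 7.1], extended by continuity):
$$\int_0^\infty\Big|\int_0^\infty g(t)K_{it}(v)\,dt\Big|^2\frac{dv}v=\frac{\pi^2}2\int_0^\infty\frac{|g(t)|^2\,dt}{t\sinh\pi t}.\tag{4}$$

### 2.2. Fourier expansions

For $0\ne n\in\mathcal O$, let $\lambda_j(n)$ be the eigenvalue on $u_j$ of
$$T_nu(z)=|n|^{-1}\sum_{\gamma\in\mathcal R_1\backslash\mathcal R_n}u(\gamma z).$$
Trivially $\lambda_j(n)\ll|n|^2$. Put
$$U_j(x,y)=\sum_{n\ne0}\lambda_j(n)\,yK_{it_j}(2\pi|n|y)\,e[nx].$$
Let $\mathfrak d$ generate the reduced discriminant of $\mathcal R$; it is squarefree. We use three standard facts.

**(a)** The $U_j$ are pairwise orthogonal cuspidal newforms on $\Gamma_0(\mathfrak d)\subset\mathrm{PSL}_2(\mathcal O)$. In the Picard case $\mathfrak d=1$ and $U_j$ is a multiple of $u_j$ [BM, (8.8), (8.17)]. In the compact case this is the Jacquet–Langlands correspondence with multiplicity one [JL].

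**(b)** The Atkin–Lehner involutions $W_d$, for $d\mid\mathfrak d$, permute the cusps transitively. We have $\lambda_j(d)\lambda_j(n)=\lambda_j(dn)$ and $U_j\circ W_d=\pm|d|\lambda_j(d)U_j$, with a sign independent of $j$.

**(c)** Rankin–Selberg theory gives $\|U_j\|^2\asymp L(1,\operatorname{Ad}u_j)|\Gamma(1+it_j)|^2$. For $t_j\ge1$ one has $t_j^{-\varepsilon}\ll L(1,\operatorname{Ad}u_j)\ll t_j^\varepsilon$ (see [HL], and [K], [Mag] for number fields). Hence
$$\|U_j\|^2\gg t_j^{1-\varepsilon}e^{-\pi t_j}\qquad(t_j\ge1).\tag{5}$$

It follows that there is $y_0=y_0(M)\in(0,1)$ such that, for every finitely supported sequence $b_j$,
$$\sum_j|b_j|^2\|U_j\|^2\ll\sum_{n\ne0}\int_{y_0}^\infty\Big|\sum_jb_j\lambda_j(n)K_{it_j}(2\pi|n|y)\Big|^2\frac{dy}y.\tag{6}$$
Indeed, the left side is $\|\sum b_jU_j\|^2$. For small $y_1$ the sets $W_d\{y\ge y_1\}$ cover $\Gamma_0(\mathfrak d)\backslash\mathbb H$. On each of them apply Parseval in $x\in\mathbb C/\mathcal O$, use (b), and rescale $y$ by $|d|$. By (2) and dominated convergence, (6) also holds whenever $b_j\ll e^{\phi|t_j|}$ with $\phi<\pi/2$.

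### 2.3. The pre-trace formula

For $z=g\cdot(0,1)$ with $g\in\mathrm{SL}_2(\mathbb C)$, let $\|\gamma\|_z$ be the Frobenius norm of $g^{-1}\gamma g$. For invertible $\gamma$,
$$\|\gamma\|_z^2=2|\det\gamma|\cosh d(z,\gamma z).$$
For $\operatorname{Re}v>0$, the Selberg transform of the point-pair invariant $e^{-v\cosh d}$ is
$$\frac{4\pi}t\int_0^\infty e^{-v\cosh r}\sin(tr)\sinh r\,dr=\frac{4\pi}vK_{it}(v).$$

Let $f\in C_c^\infty(M)$ have mean zero, and let $\operatorname{Re}s>0$. Take $v=2\pi|n|s$ and apply $T_n$ to the spectral expansion of the automorphic kernel [EGM, Ch. 6, Theorem 4.1]. Integrating against $f$ on the diagonal gives
$$G_n(s):=\frac s4\int_Mf(z)\sum_{\gamma\in\mathcal R_n}e^{-\pi s\|\gamma\|_z^2}\,dv(z)=\int K_{it}(2\pi|n|s)\,dm_n(t),\tag{7}$$
where
$$dm_n=\sum_j\mu_j(f)\lambda_j(n)\,\delta_{t_j}+c_0\,\mu_t(f)\lambda_t(n)\,\mathbf 1_{t>0}\,dt .$$
The second term occurs only in the Picard case. There $c_0$ is a constant, $\lambda_t(n)=\frac14\sum_{d\mid n}|n/d^2|^{it}$, and $\mu_t(f)=\int_Mf|E(z,1+it)|^2dv$, with $E$ the Eisenstein series.

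In the Picard case, let $\operatorname{ht}(z)$ be the largest $y$-coordinate on the orbit $\Gamma z$. Suppose that $f$ is supported in $\operatorname{ht}\le Z$, with $Z\ge2$. The logarithmic derivative of the scattering coefficient at $1+it$ is bounded by a power of $\log(2+t)$. The Maass–Selberg relation [EGM, Chs. 6 and 8] and the divisor bound therefore give
$$\mu_t(f)\lambda_t(n)\ll\big(Z|n|(1+t)\big)^\varepsilon\sup|f|.\tag{8}$$

### 2.4. Local smoothing

Guth, Wang and Zhang [GWZ, Theorem 1.2] proved Sogge's local smoothing conjecture in $2+1$ dimensions. In particular, for every $\varepsilon>0$, a solution of the wave equation with initial data $(u_0,u_1)$ satisfies
$$\|u\|_{L^4(\mathbb R^2\times[1,2])}\ll_\varepsilon\|u_0\|_{W^{\varepsilon,4}}+\|u_1\|_{W^{\varepsilon-1,4}}.$$
We need a periodic form.

**Lemma 4.** *Let $P(x)=\sum c_\xi e[\xi x]$, summed over $\xi\in\frac14\mathcal O$ with $|\xi|\le N$. Put $P_\tau(x)=\sum c_\xi e^{-2\pi i\tau|\xi|}e[\xi x]$. For every $U>0$,*
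$$\frac1U\int_{U\le|\tau|\le2U}\|P_\tau\|_4^4\,d\tau\ll(2+UN)^\varepsilon\|P\|_4^4 .$$

*Proof.* Rescale space and time by $U$. For $g$ on $\mathbb R^2$ with Fourier support in $|\xi|\le2N$, the quoted theorem gives
$$\frac1U\int_{U\le|\tau|\le2U}\|e^{-i\tau\sqrt{-\Delta}}g\|_{L^4(\mathbb R^2)}^4d\tau\ll(2+UN)^\varepsilon\|g\|_{L^4(\mathbb R^2)}^4 .$$
Take $g(x)=P(x)\chi(\delta x)$ with $0\ne\widehat\chi\in C_c^\infty$. Since $\big||\xi+\delta\zeta|-|\xi|\big|\le\delta|\zeta|$, the Hausdorff–Young inequality shows that $e^{-i\tau\sqrt{-\Delta}}g$ differs from $P_\tau(x)\chi(\delta x)$ by $O_{P,U,\chi}(\delta^{1/2})$ in $L^4(\mathbb R^2)$. Multiply the inequality by $\delta^2$ and let $\delta\to0$. ∎

## 3. The theta series

Fix $T\ge10$ and normalize $\|f\|_{C^{24}}=1$. By dyadic summation, Theorem 1 follows from
$$\sum_{T/2<t_j\le T}|\mu_j(f)-\langle f\rangle|^2\ll T^{1+\varepsilon}.\tag{9}$$

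In the compact case, replace $f$ by $f-\langle f\rangle$. In the Picard case, replace it by $(f-c)\,w_0(\operatorname{ht}/T^2)$, with $c$ chosen to make the mean zero. The region $\operatorname{ht}>T^2$ has volume $O(T^{-4})$, so $c=\langle f\rangle+O(T^{-4})$. For $T/2<t_j\le T$, this region has $\mu_j$-mass $O(T^{-4})$, by the Fourier expansion, (5), and (2) with $\alpha=\frac\pi2-\frac1{2T}$. So the replacement changes each difference in (9) by $O(T^{-4})$.

*From now on $f$ has mean zero and $\|f\|_{C^{24}}\ll1$. In the Picard case it is supported in $\operatorname{ht}\le4T^2$.*

### Unfolding

Let $a_k=\operatorname{diag}(2^{k/2},2^{-k/2})$. There are smooth functions $f_k$, for $0\le k\le k_0\ll\log T$, supported in a fixed compact set $\mathcal K\subset\mathbb H$ and with $\|f_k\|_{C^{24}}\ll1$, such that
$$\int_MfF\,dv=\sum_k4^{-k}\int_{\mathbb H}f_k(z)F(a_kz)\,dv(z)\tag{10}$$
for every continuous $F$ on $M$.

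In the compact case take $k_0=0$ and $f_0=\Omega_0f$, where $\Omega_0\in C_c^\infty(\mathbb H)$ has $\sum_{\gamma\in\Gamma}\Omega_0(\gamma z)=1$.

In the Picard case choose $\chi_1\in C_c^\infty(\mathbb C)$ and $\chi_2\in C_c^\infty(1,4)$ with
$$\sum_{m\in\mathcal O}\chi_1(x+m)=1,\qquad\sum_{k\in\mathbb Z}\chi_2(2^{-k}y)=1.$$
For $k\ge1$ put $\Omega_k(x,y)=\frac124^{-k}\chi_1(2^{-k}x)\chi_2(2^{-k}y)$. The stabilizer of $\infty$ acts by $x\mapsto\pm x+m$, and every other element of $\Gamma$ moves the horoball $y>1$ off itself. Hence
$$\sum_{\gamma\in\Gamma}\Omega_k(\gamma z)=\chi_2(2^{-k}\operatorname{ht}z).$$
The function $1-\sum_{k\ge1}\chi_2(2^{-k}\operatorname{ht}z)$ is smooth and compactly supported on $M$, so it is the $\Gamma$-sum of some $\Omega_0\in C_c^\infty(\mathbb H)$. Now take $f_k(z)=4^k(\Omega_kf)(a_kz)$. The derivative bounds hold because $a_k$ is an isometry.

Taking $F=1$ in (10) gives
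$$\sum_k4^{-k}\int f_k\,dv=0.\tag{11}$$

### Factorization

Let $\mathfrak s\cong\mathbb C^3$ be the space of traceless matrices. For $\nu\in\mathcal O/2\mathcal O$ put $L_\nu=\{Q\in\mathfrak s:\nu/2+Q\in\mathcal R\}$. Each $\gamma\in\mathcal R$ is uniquely $h/2+Q$, with $h\in\mathcal O$ and $Q\in L_{h\bmod2}$. Moreover
$$\det\gamma=h^2/4+\det Q,\qquad\|\gamma\|_z^2=|h|^2/2+\|Q\|_z^2 .$$
Define $G_0$ by the first formula in (7). Then
$$\sum_{n\in\mathcal O}G_n(s)e[nx]=\frac s4\sum_\nu\theta_\nu(x,s)H_\nu(x,s),\tag{12}$$
where
$$\theta_\nu(x,s)=\sum_{h\equiv\nu\ (2)}e[xh^2/4]\,e^{-\pi s|h|^2/2},$$
$$H_\nu(x,s)=\sum_k4^{-k}\sum_{Q\in L_\nu}e[x\det Q]\int f_k(z)\exp\big(-\pi s\|a_k^{-1}Qa_k\|_z^2\big)\,dv(z).$$

Write $s=\eta+i\tau$. Uniformly in $\tau$,
$$\|\theta_\nu(\cdot,s)\|_4^4\le\sum_{m\in\mathcal O}\Big(\sum_{h_1^2+h_2^2=m}e^{-\pi\eta(|h_1|^2+|h_2|^2)/2}\Big)^2\ll(1+\eta^{-1})^{2+\varepsilon}.\tag{13}$$
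To see this, factor $m=(h_1+ih_2)(h_1-ih_2)$. The inner sum is $O(|m|^\varepsilon e^{-\pi\eta|m|/2})$ for $m\neq0$, and $O(1+\eta^{-1})$ for $m=0$.

## 4. Two lemmas on the ternary factor

Call a family $(B_k)_{k\le k_0}$ of smooth compactly supported functions on $\mathfrak s$ *balanced* if
$$\sum_k4^{-k}B_k(0)=0,\qquad\sum_k4^{-k}\int_{\mathfrak s}B_k(Q)e[\beta\det Q]\,dQ=0\quad\text{for all }\beta\in\mathbb C.$$
Conjugation preserves $\det Q$ and $dQ$. By (11), every such family of the form
$$B_k(Q)=\int f_k(z)\,\Phi(\|Q\|_z^2,\det Q)\,dv(z),\tag{14}$$
with $\Phi$ independent of $k$, is therefore balanced.

**Lemma 5.** *Let $(B_k)$ be balanced and supported in a fixed ball, with $\|B_k\|_{C^{11}}\le1$. For $R>0$ put*
$$P(x)=\sum_k4^{-k}\sum_{Q\in L_\nu}B_k(a_k^{-1}Qa_k/R)\,e[x\det Q].$$
*Then $\|P\|_4\ll R^2(1+R)^{1+\varepsilon}\log T$.*

*Proof.* An $\mathcal O$-basis of $\frac12L_0$ gives coordinates $v\in\mathbb C^3$ on $\mathfrak s$. In these coordinates $L_\nu$ is a residue class modulo $2$ in $\mathcal O^3$, if it is not empty. Also $D(v)=4\det Q$ is a nondegenerate quadratic form with coefficients in $\mathcal O$. In the Picard case we take
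$$Q=\frac12\begin{pmatrix}v_1&v_2\\v_3&-v_1\end{pmatrix}.$$
With $Y=2^k$, the matrix $a_k^{-1}Qa_k$ has coordinates $(v_1,v_2/Y,Yv_3)$. This holds trivially in the compact case, where $Y=1$.

Suppose $R\le1$. The terms with $Q=0$ cancel. For each $k$ there are $O(Y^2R^2)$ other nonzero terms. This proves the lemma in that range.

Now let $R\ge1$. By Dirichlet's approximation theorem in $\mathcal O$, write
$$x/4=c/q+\beta,\qquad(c,q)=1,\quad0<|q|\le R,\quad|\beta|\ll(|q|R)^{-1}.$$
Put $\Lambda=1+|\beta|R^2$ and $\sigma=\sigma(x)=R/(|q|\Lambda)$. Then $\sigma\gg1$, and
$$\|\sigma\|_4^4\ll\sum_{0<|q|\le R}|q|^2\cdot\frac{R^4}{|q|^4}\int_{\mathbb C}\frac{d\beta}{(1+|\beta|R^2)^4}\ll\log2R.\tag{15}$$

By Poisson summation modulo $2q$, the inner sum in $P(x)$ equals $\sum_{m\in\mathcal O^3}\mathcal G(m)I_k(m)$, where
$$\mathcal G(m)=|2q|^{-6}\sum_{v\in L_\nu/2q\mathcal O^3}e\Big[\frac{cD(v)}q+\frac{m\cdot v}{2q}\Big],$$
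$$I_k(m)=R^6\int_{\mathbb C^3}B_k(v)\,e[\beta R^2D(v)-\xi\cdot v]\,dv,\qquad\xi=\frac R{2q}\Big(m_1,Ym_2,\frac{m_3}Y\Big).$$
The terms with $m=0$ cancel in the sum over $k$, because the family is balanced.

Let $S$ be the Gram matrix of $D$. Squaring and differencing bounds the squared modulus of the sum in $\mathcal G(m)$ by
$$|q|^6\,\#\{w\bmod q:4cSw\equiv0\}\ll|q|^6.$$
So $\mathcal G(m)\ll|q|^{-3}$. Next,
$$I_k(m)\ll R^6\Lambda^{-3}(1+|\xi|/\Lambda)^{-8}.$$
If $|\xi|$ exceeds a large multiple of $\Lambda$, this follows from eleven integrations by parts. Otherwise use the trivial bound together with Fresnel's formula for a nondegenerate quadratic phase in six real variables. The latter bounds the integral by $O(|\beta R^2|^{-3}\|\widehat B_k\|_{L^1})$.

The terms with $m\ne0$ therefore contribute
$$\ll R^3\sigma^3\sum_{m\ne0}\big(1+\sigma|(m_1,m_2,m_3/Y)|\big)^{-8}.$$
The part of this sum with $m_1=m_2=0$ is $O(Y^2\sigma^{-2})$. The rest is at most
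$$\sum_{(m_1,m_2)\ne0}(\sigma|(m_1,m_2)|)^{-5}\sum_{m_3}(1+\sigma|m_3|/Y)^{-3}\ll\sigma^{-5}(1+Y^2\sigma^{-2})\ll Y^2\sigma^{-2}.$$
Since $4^{-k}Y^2=1$, we obtain $P(x)\ll R^3\sigma(x)\log T$. Now apply (15). ∎

For $W$ smooth on $[0,\infty)$ and supported in $[0,4]$, and for real $\lambda$, put
$$J_k(Q,\lambda)=\int f_k(z)\,W(\|Q\|_z^2)\,e^{-\pi i\lambda\|Q\|_z^2}\,dv(z).$$
As a function of $Q$, this is supported in a fixed ball and in $|\det Q|\le2$.

**Lemma 6.** *Suppose $W$ is supported in $[\frac14,4]$ and $|\lambda|\ge1$. Then*
$$J_k(Q,\lambda)=\lambda^{-1}\Big(B_k^0(Q,\lambda)+e^{-2\pi i\lambda|\det Q|}B_k^1(Q,\lambda)\Big).$$
*For $i=0,1$ and each $\lambda$, the families $B_k^i$ and $\lambda\partial_\lambda B_k^i$ are balanced. They are supported in a fixed ball and in $|\det Q|\le2$, and their $C^{11}$ norms in $Q$ are $O(\|W\|_{C^{24}})$.*

*Proof.* Let $\omega$ be smooth on $\mathbb C$, equal to $0$ for $|\xi|\le\frac1{32}$ and to $1$ for $|\xi|\ge\frac1{16}$. Define
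$$B_k^0=\lambda\,(1-\omega(\det Q))\,J_k,\qquad B_k^1=\lambda\,\omega(\det Q)\,e^{2\pi i\lambda|\det Q|}J_k .$$
These families and their $\lambda$-derivatives have the form (14). It remains to bound their norms.

Let $z=g\cdot(0,1)$ and $N=g^{-1}Qg$. The derivative of $\|Q\|_z^2$ in the direction of a traceless Hermitian matrix $A$ is $2\operatorname{tr}(A(N^*N-NN^*))$. So $z$ is a critical point only if $N$ is normal, in which case $\|Q\|_z^2=2|\det Q|$.

There is thus no critical point on the compact set where $z\in\mathcal K$, $\frac14\le\|Q\|_z^2\le4$ and $|\det Q|\le\frac1{16}$. The required derivatives of $B_k^0$ produce at most thirteen powers of $\lambda$, and thirteen integrations by parts in $z$ remove them.

For $B_k^1$, the matrix $Q$ lies in a compact set on which $|\det Q|\ge\frac1{32}$. Locally we can choose $g(Q)\in\mathrm{SL}_2(\mathbb C)$ smoothly so that $g(Q)^{-1}Qg(Q)=\operatorname{diag}(\zeta,-\zeta)$. For $z=g(Q)\cdot(x,y)$, direct calculation gives
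$$\|Q\|_z^2=2|\det Q|+|w|^2,\qquad w=2|\zeta|x/y .$$
Use $(w,y)$ as variables and integrate out $y$. This gives
$$e^{2\pi i\lambda|\det Q|}J_k(Q,\lambda)=\int_{\mathbb C}b(Q,w)e^{-\pi i\lambda|w|^2}dw=\frac1{i\lambda}\int_{\mathbb C}\widehat b(Q,u)\,e^{\pi i|u|^2/\lambda}du .$$
Here $b$ is independent of $\lambda$, has bounded support in $w$, and has $C^{24}$ norm $O(\|W\|_{C^{24}})$. The $Q$-derivatives of $\widehat b$ of order at most $11$ are therefore $O(\|W\|_{C^{24}}(1+|u|)^{-5})$. Differentiation under the integral sign completes the proof. ∎

## 5. The mean square at complex height

**Proposition 7.** *For $U\ge\eta>0$,*
$$\sum_{n\ne0}\int_{-U}^U|G_n(\eta+i\tau)|^2d\tau\ll U(1+\eta^{-1})^2\,(T+U+\eta^{-1})^\varepsilon .$$

*Proof.* Cover $[-U,U]$ by $I_0=[-\eta,\eta]$ and the intervals $\pm[U_1,2U_1]$, where $U_1=2^i\eta\le U$ and $i\ge0$. Their total length is $O(U)$. For $I_0$ put $U_1=\eta$. For any one of these intervals $I$, write
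$$\|F\|_I=\Big(\frac1{|I|}\int_I\|F(\cdot,\eta+i\tau)\|_4^4\,d\tau\Big)^{1/4}.$$
By (12), Parseval and Hölder,
$$\sum_n|G_n(s)|^2\ll\sum_\nu\|\theta_\nu\|_4^2\,\|sH_\nu\|_4^2.$$
In view of (13), it suffices to prove
$$\|sH_\nu\|_I\ll(1+\eta^{-1})^{1/2}(T+U+\eta^{-1})^\varepsilon.\tag{16}$$

For $l\ge0$ let $R_l=2^lU_1^{-1/2}$. For $l\ge1$ let $w_l(p)=w_0(p)-w_0(4p)$, which is supported in $[\frac14,4]$. Then $\sum_{l\ge0}w_l(p/R_l^2)=1$. Inserting this partition with $p=\|a_k^{-1}Qa_k\|_z^2$ gives $H_\nu=\sum_lH^{(l)}$. With $R=R_l$,
$$H^{(l)}(x,s)=\sum_k4^{-k}\sum_{Q\in L_\nu}J_k(a_k^{-1}Qa_k/R,\ \tau R^2)\,e[x\det Q],$$
where $J_k$ is formed with $W(p)=w_l(p)e^{-\pi\eta R^2p}$. We claim that
$$\|sH^{(l)}\|_I\ll\frac{(1+R)^{1+\varepsilon}\,(2+UR^2)^\varepsilon\,\log T}{(1+\eta R^2)^2}.\tag{17}$$

*Case 1: $l=0$ or $I=I_0$.* If $l=0$, then $|s|R^2\le3$. If $I=I_0$ and $l\ge1$, then $|s|\le2\eta$, and $p\ge\frac14$ on the support of $w_l$. In either event $w_l(p)e^{-\pi sR^2p}$ has $C^{11}$ norm
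$$\ll(1+|s|R^2)^{-1}(1+\eta R^2)^{-2}.$$
The same bound then holds for the balanced family $J_k(\cdot,\tau R^2)$. Lemma 5, applied for each $\tau$, gives (17).

*Case 2: $l\ge1$ and $I\ne I_0$.* Now $\lambda=\tau R^2$ satisfies $|\lambda|\ge1$ and $|s/\lambda|\ll R^{-2}$. Also $\|W\|_{C^{24}}\ll(1+\eta R^2)^{-2}$. Apply Lemma 6. Its phase factor becomes
$$e^{-2\pi i\lambda|\det(Q/R)|}=e^{-2\pi i\tau|\det Q|}.$$
This is exactly the multiplier in Lemma 4 at the frequency $\xi=\det Q$. These frequencies satisfy $|\xi|\le2R^2$.

To remove the dependence of the amplitudes on $\tau$, fix $\tau_0\in I$ and write
$$B_k^i(Q,\tau R^2)=B_k^i(Q,\tau_0R^2)+\int_{\tau_0}^\tau(\lambda\partial_\lambda B_k^i)(Q,\tau'R^2)\,\frac{d\tau'}{\tau'}.$$
Since $\int_Id\tau'/|\tau'|=\log2$, Minkowski's inequality reduces us to balanced amplitudes independent of $\tau$. For $i=0$ apply Lemma 5. For $i=1$ apply Lemma 4 and then Lemma 5. This proves (17).

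Finally, sum (17) over $l$. There are $O(\log(2+U))$ terms with $R\le1$, and the terms decay geometrically once $R>1+\eta^{-1/2}$. This gives (16). ∎

## 6. A Bessel inversion

For $\eta>0$ and $b\ge0$, write $(\eta,b)=(y\cos\phi,y\sin\phi)$ with $0\le\phi<\pi/2$, and define
$$F_n(\eta,b)=\int\cosh(\phi t)\,K_{it}(2\pi|n|y)\,dm_n(t).\tag{18}$$
Proposition 7 controls $G_n$, whereas (6) requires $F_n$. Both are Bessel transforms of the same measure. We now recover the second from the first.

**Proposition 8.** *For $\eta,Y>0$, $n\ne0$ and $0<\delta<1$,*
$$\int_0^Y|F_n(\eta,b)|^2db\ll(1+|n|Y)^\delta\int_{\mathbb R}\frac{|G_n(\eta+i\tau)|^2}{(1+|\tau|/Y)^{1+\delta}}\,d\tau,$$
*with an absolute implied constant.*

*Proof.* The right side is finite by Proposition 7. Put $\kappa=2\pi|n|$. For $r\ge0$ let $X=\kappa\cosh r$ and $\xi=\kappa\sinh r$, so that $X^2=\xi^2+\kappa^2$. Normalize the Fourier transform by $\Phi(X)=\int\widehat\Phi(\tau)e^{-i\tau X}d\tau$. The functional
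$$\ell(\Phi)=\int_{\mathbb R}\widehat\Phi(\tau)\,G_n(\eta+i\tau)\,d\tau$$
is continuous on the Sobolev space $H^1(\mathbb R)$, by Cauchy–Schwarz.

For Schwartz functions $\Phi$, (1) and (7) give
$$\ell(\Phi)=\int\Big(\int_0^\infty\Phi(X)e^{-\eta X}\cos(tr)\,dr\Big)dm_n(t).\tag{19}$$
To justify the interchange, use (2) with $\alpha=\operatorname{Re}v/(4|v|)$. It shows that $\int|K_{it}(\kappa(\eta+i\tau))|\,d|m_n|(t)$ grows at most polynomially in $\tau$.

By (19), $\ell$ vanishes on $C_c^\infty(-\infty,\kappa)$. By density, $\ell(\Phi)$ depends only on the restriction of $\Phi\in H^1(\mathbb R)$ to $[\kappa,\infty)$.

Take $c\in C_c^\infty(0,Y)$ with $\|c\|_{L^2}=1$, and put $\psi(\xi)=\int c(b)\cos(b\xi)\,db$. This is an even, entire Schwartz function, and $\|\psi^{(i)}\|_{L^2}\ll Y^i$ for $i=0,1,2$. Define
$$\Psi(X)=\psi\big(\sqrt{X^2-\kappa^2}\big)\qquad(X\ge\kappa).$$
Since $\psi$ is even, $\Psi$ has a Schwartz extension to $\mathbb R$. Hence (3), (18) and (19) give the inversion formula
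$$\int c(b)F_n(\eta,b)\,db=\ell(\Psi).\tag{20}$$
Any $H^1$ extension of $\Psi$ may be used on the right. We use even reflection about $\kappa$, and estimate three norms.

First, since $dX=(\xi/X)\,d\xi$ and $\xi\le X$, we have $\int|\widehat\Psi|^2d\tau\ll1$.

Second, $\int|\tau||\widehat\Psi|^2d\tau$ is a constant multiple of
$$\iint\frac{|\Psi(X)-\Psi(X')|^2}{(X-X')^2}\,dX\,dX'.$$
By reflection, this is at most four times the integral over $X,X'\ge\kappa$. In that region
$$\frac{dX\,dX'}{(X-X')^2}=\frac{(X+X')^2}{XX'}\cdot\frac{\xi\xi'}{(\xi+\xi')^2}\cdot\frac{d\xi\,d\xi'}{(\xi-\xi')^2}\le\frac{d\xi\,d\xi'}{(\xi-\xi')^2},$$
because $X/X'$ lies between $1$ and $\xi/\xi'$. Therefore
$$\int|\tau||\widehat\Psi|^2d\tau\ll\int|\tau||\widehat\psi|^2d\tau\ll Y .$$

Third, $\psi'(0)=0$, so Hardy's inequality gives $\|\psi'/\xi\|_{L^2}\le2\|\psi''\|_{L^2}$. Thus
$$\int\tau^2|\widehat\Psi|^2d\tau\ll\int_0^\infty|\psi'(\xi)|^2\Big(1+\frac\kappa\xi\Big)d\xi\ll Y^2(1+\kappa Y).$$

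With $\varrho=1+|\tau|/Y$, we have shown that $\int|\widehat\Psi|^2\varrho\ll1$ and $\int|\widehat\Psi|^2\varrho^2\ll1+\kappa Y$. By Hölder's inequality,
$$\int|\widehat\Psi|^2\varrho^{1+\delta}d\tau\ll(1+\kappa Y)^\delta .$$
Apply Cauchy–Schwarz to (20) and take the supremum over $c$. ∎

## 7. Proof of Theorem 1

Let $\phi\in\mathcal I=[\frac\pi2-\frac2T,\frac\pi2-\frac1T]$. Apply (6) with $b_j=\mu_j(f)\cosh(\phi t_j)$. By (5), for $T/2<t_j\le T$ we have $\cosh^2(\phi t_j)\|U_j\|^2\gg T^{1-\varepsilon}$. Hence
$$T^{1-\varepsilon}\sum_{T/2<t_j\le T}|\mu_j(f)|^2\ll\sum_{n\ne0}\int_{y_0}^\infty|F_n^{\rm disc}(y\cos\phi,y\sin\phi)|^2\frac{dy}y.\tag{21}$$
Here $F_n=F_n^{\rm disc}+F_n^{\rm cont}$ according to the two parts of $m_n$. We show that the right side of (21) is $O(T^{2+\varepsilon})$ on average over $\phi\in\mathcal I$.

**Truncation.** Use (2) with $\alpha=\frac\pi2-\frac1{2T}$, so that $\cos\alpha\ge1/(\pi T)$. This gives
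$$F_n^{\rm disc}\ll|n|^2K_1(2|n|y/T)\sum_je^{-\operatorname{Re}t_j/(2T)}\ll|n|^2T^3K_1(2|n|y/T).$$
The range $|n|y>T^{1+\varepsilon}$ therefore contributes $O(1)$ to (21). We may restrict to $|n|\le N$ and $y\le N$, where $N=T^{1+\varepsilon}/y_0$.

**The continuous spectrum.** For $t\le1$ use (8) and $|K_{it}|\le K_0$. For $t\ge1$ use (8) and (4). We get
$$\int_{y_0}^\infty|F_n^{\rm cont}|^2\frac{dy}y\ll(|n|T)^\varepsilon\Big(1+\int_1^\infty t^{\varepsilon-1}e^{-2t/T}dt\Big)\ll(|n|T)^{2\varepsilon}.$$
The sum over $|n|\le N$ is $O(T^{2+\varepsilon})$. So we may replace $F_n^{\rm disc}$ by $F_n$ in the remaining range.

**The main range.** Split $[y_0,N]$ into $O(\log T)$ intervals $[Y,2Y]$. If $y\in[Y,2Y]$ and $\phi\in\mathcal I$, then
$$\frac Y{2T}\le\eta\le\frac{4Y}T,\qquad0\le b\le2Y,\qquad\frac{dy\,d\phi}y=\frac{d\eta\,db}{y^2}.$$
For such $\eta$ we have $\eta\le Y$ and $1+\eta^{-1}\ll T$.

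Apply Proposition 8 on $[0,2Y]$ with a small $\delta>0$. Then apply Proposition 7 with $U=2^iY$ for $i\ge0$, taking its $\varepsilon$ to be $\delta/2$. This gives
$$\sum_{0<|n|\le N}\int_0^{2Y}|F_n(\eta,b)|^2db\ll N^{2\delta}\sum_{i\ge0}2^{-i(1+\delta)}\cdot2^iY\,T^2(2^iN)^{\delta/2}\ll YT^2N^{3\delta}.$$
Since $\delta$ is arbitrary and $|\mathcal I|=1/T$, it follows that
$$\frac1{|\mathcal I|}\int_{\mathcal I}\sum_{0<|n|\le N}\int_Y^{2Y}|F_n|^2\,\frac{dy}y\,d\phi\ll\frac T{Y^2}\cdot\frac YT\cdot YT^{2+\varepsilon}=T^{2+\varepsilon}.$$

Sum over $Y$ and average (21) over $\mathcal I$. We obtain
$$\sum_{T/2<t_j\le T}|\mu_j(f)|^2\ll T^{1+\varepsilon}.$$
This is (9), and Theorem 1 follows. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* Assume Hypothesis QV with exponent $q$, and assume that
$$\sum_{0<t_j\le T}X^{it_j}\ll T^{7/4+\vartheta+\varepsilon}X^{1/4+\varepsilon}+T^2\tag{22}$$
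for some $\vartheta\in[0,\frac14]$. Under these assumptions [CK, Theorem 1.1] proves the stated asymptotic with error exponent
$$\max\Big(\frac{6-4\vartheta}{5-4\vartheta},\ \frac{2q}{q+1}\Big)+\varepsilon .$$
Theorem 1 gives $q=1$.

Koyama's argument [K], which uses the spherical case of the sum formula [BM, Theorem 10.1], deduces (22) from
$$\sum_{t_j\le T}|L(\tfrac12+ir,\operatorname{Ad}u_j)|^2\ll(1+|r|)^{O(1)}T^{3+4\vartheta+\varepsilon};$$
see [BCCFL, §3] and [CK, §1.2]. Li and Qi [LQ, Theorem 1] prove this with $\vartheta=0$, which gives the exponent $6/5$. ∎

This is our only use of the preprint [LQ]. Without it, the value $\vartheta=\frac14$ from [BCCFL] gives the exponent $5/4$.

*Proof of Corollary 3.* Ichino's formula [I], made quantitative at the complex place by Marshall [Mar], gives
$$|\mu_j(\psi)|^2\asymp_\psi\frac{L(\frac12,u_j\times u_j\times\psi)}{t_j^2\,L(1,\operatorname{Ad}u_j)^2}.$$
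The function $\psi$ has mean zero and bounded derivatives. Apply Theorem 1 and the bound $L(1,\operatorname{Ad}u_j)\ll t_j^\varepsilon$. ∎
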